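\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\I}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathsf g}
\newcommand{\h}{\mathsf h}
\newcommand{\sk}{\mathsf k}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\m}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
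\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\re}{\operatorname{Re}}

\title[Asymptotic stability of large solitary waves]{Asymptotic stability of large-amplitude capillary-gravity solitary waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns solitary capillary-gravity waves on the interface between two ideal fluids of finite depth, or on the surface of a single fluid. We prove that a wave of any amplitude is asymptotically stable for the full Euler equations if it is slower than every linear wave packet, passes the energy--momentum test, and has no embedded eigenvalue. If its slope is at most $1/5$, no a priori bound on the solution is needed. At large Bond number we verify the hypotheses for waves whose amplitude is comparable to the depth, including surface waves whose trough reaches $7/8$ of the way to the bed. For every supercritical Bond number, they hold along the entire energetically stable branch issuing from the state of rest, apart from a discrete set of speeds.

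The proof rests on a virial identity that closes in the energy space, and on a second one that excludes embedded eigenvalues at all amplitudes in the long-wave limit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A small disturbance of a stable solitary wave is expected to radiate away and leave behind a solitary wave of slightly different speed. For the Korteweg--de Vries equation this is a theorem \cite{PW94,MM}. The literature on the free boundary Euler equations stops well short of it. With surface tension, conditional orbital or energetic stability is known for surface waves \cite{Mielke,Buffoni,GW}, and was extended to internal waves by Chen and Walsh \cite{CW} and Sinambela \cite{Sinambela}. These results show that the disturbance stays small, but not that it leaves. They concern waves of small amplitude, and they assume that the solution is bounded in a norm stronger than the energy. Without surface tension, Pego and Sun \cite{PS} proved linear asymptotic stability of small waves, and Lin \cite{Lin} studied the linear instability of large ones. In this paper we prove nonlinear asymptotic stability of waves of large amplitude.

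The setting is that of \cite{CW}. Fluids of constant densities $\rho_->\rho_+\ge0$ occupy
\[
\Omega_+(\eta)=\{\eta(t,x)<y<d_+\},\qquad \Omega_-(\eta)=\{-d_-<y<\eta(t,x)\}.
\]
The velocity potentials $\Phi_\pm$ are harmonic and satisfy $\partial_y\Phi_\pm=0$ on $y=\pm d_\pm$. On the interface,
\begin{equation}\label{euler}
\partial_t\eta=\bn\cdot\nabla\Phi_\pm,\qquad
\sum\mp\rho_\pm\Big(\partial_t\Phi_\pm+\tfrac12|\nabla\Phi_\pm|^2+g\eta\Big)=\sigma\sk(\eta).
\end{equation}
Here $g,\sigma>0$, $\bn=(-\eta',1)$, $\sk(\eta)=(\eta'/\jb{\eta'})'$, and $\jb{s}=\sqrt{1+s^2}$. Primes denote $x$-derivatives and $\sum$ is the sum over $\pm$. Surface water waves are the case $\rho_+=0$, in which the upper fluid is omitted throughout and we put $d_+=d_-$.

\subsection{Statement of results}

Let $\g:=g(\rho_--\rho_+)$. For a wave of speed $c>0$, the dimensionless parameters are
\[
\beta=\frac{\sigma}{d_+\rho_-c^2},\quad \lambda=\frac{\g d_+}{\rho_-c^2},\quad \varrho=\frac{\rho_+}{\rho_-},\quad h=\frac{d_-}{d_+},\qquad \beta_0=\frac{\varrho+h}3,\quad\lambda_0=\varrho+\frac1h .
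\]
Each wave $U_{c_*}$ that we consider belongs to a family $U_c$, with profile $\eta_c$ and with potentials $\Phi^c_\pm$ that continue harmonically across the interface (Lemma~\ref{family}). To compare a solution with $U_c$, we translate it by $\xi$ and set
\begin{equation}\label{density}
\zeta:=\eta(\cdot+\xi)-\eta_c,\qquad
e:=\zeta^2+\min\{|\zeta'|^2,|\zeta'|\}+\sum\rho_\pm\int|\nabla\Phi_\pm-\nabla\Phi^c_\pm|^2\,dy ,
\end{equation}
where the integral is over a vertical section of the translated $\Omega_\pm(\eta)$. This is the energy density of the perturbation.

\begin{definition}\label{def}
The wave $U_{c_*}$ is \emph{asymptotically stable} if there are $\delta_0,C>0$ with the following property. Take any solution on $[0,T)$, $T\le\infty$, such that $\delta^2:=\int e\,dx\le\delta_0^2$ at $t=0$ for $(c,\xi)=(c_*,0)$. Then there are $C^1$ functions $c(t)$, $\xi(t)$ for which
\begin{gather}
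\sup_{t<T}\Big(|c-c_*|^2+\int_\R e\,dx\Big)\le C\delta^2,\label{orbital}\\
\sup_{A\ge1}\frac1A\int_0^T\!\!\int_{-A}^Ae\,dx\,dt+\int_0^T\big(|\dot c|+|\dot\xi-c|^2\big)\,dt\le C\delta^2.\label{decay}
\end{gather}
If $T=\infty$, then moreover $c(t)$ and $\xi(t)/t$ tend to a common limit $c_+$, and the translated solution converges to $U_{c_+}$: the profile in $L^p_{\rm loc}$ for all $p<\infty$, and the vortex sheet strength $\gamma$ of Section~\ref{surface} in distributions.

The wave is \emph{conditionally asymptotically stable} if, for each $R$, this holds for the solutions with $\sup_t\|\eta(t)\|_{H^2}\le R$, with $\delta_0$ depending on $R$.
\end{definition}

Our first theorem concerns waves of large amplitude. For $\lambda>\lambda_0$, let
\[
\sM(y):=\frac{\varrho}{1-y}+\frac1{h+y},\qquad
\Pi(\lambda):=\int_0^{y_\lambda}\frac{y\,\sM(y)}{\sqrt{\lambda-\sM(y)}}\,dy,
\]
where $y_\lambda\in(-h,1)$ solves $\sM(y_\lambda)=\lambda$ and $y_\lambda(\varrho-h^{-2})\ge0$.

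\begin{theorem}[Large-amplitude waves]\label{large}
Fix $\varrho$, $h$, and $\lambda>\lambda_0$ with $d\Pi/d\lambda>0$. For all sufficiently large $\beta$ there is an even solitary wave, with $\eta_c(0)/d_+\to y_\lambda$ as $\beta\to\infty$, that is asymptotically stable.

For surface water waves, $|y_\lambda|=1-1/\lambda$, and $d\Pi/d\lambda>0$ whenever $0<|y_\lambda|\le 7/8$.
\end{theorem}

These waves are long, with slope $O(\beta^{-1/2})$, but they are not small. Internal waves of similar size are covered as well. For $h=1$ and $\varrho\to1$ one finds $\Pi\to\sqrt{2(1-y_\lambda^2)}\operatorname{artanh}|y_\lambda|$, so any fixed amplitude up to $4/5$ of the layer depth is allowed when the densities are close.

Theorem~\ref{large} is deduced from a criterion that involves no asymptotic regime. Its hypotheses are stated precisely in Section~\ref{linear}. Informally, (H1) says that the wave is slower than every linear group velocity, (H2) is the energy--momentum condition used in the orbital theory \cite{GSS,VWW}, and (H3) says that the linearized problem has no nonzero imaginary eigenvalue.

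\begin{theorem}[General criterion]\label{criterion}
A solitary wave satisfying \textup{(H1)--(H3)} is conditionally asymptotically stable. If also $\|\eta_{c_*}'\|_{L^\infty}\le1/5$, then it is asymptotically stable.
\end{theorem}

Lastly, we show that (H3) is almost automatic when the surface tension is strong. This means that $\beta/\lambda>\beta_0/\lambda_0$, a condition independent of $c$ which reads $\sigma/(\rho_-gd_-^2)>1/3$ for one fluid.

\begin{theorem}[Strong surface tension]\label{branch}\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
\item All sufficiently small waves in the KdV and Gardner families with $\beta>\beta_0$, described in Section~\ref{smallsec}, satisfy \textup{(H1)--(H3)} and are asymptotically stable.
\item Fix the physical parameters with $\beta/\lambda>\beta_0/\lambda_0$. Let $I\ni c\mapsto\eta_c\in H^4$ be a continuous curve of solitary waves satisfying $\lambda>\lambda_0$ and \textup{(H2)}, defined on an open interval $I$. Suppose that it contains a wave from part \textup{(a)} or from Theorem~\ref{large}. Then Theorem~\ref{criterion} applies for every $c\in I$ outside a set with no accumulation point in $I$.
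\end{enumerate}
\end{theorem}

Thus asymptotic stability extends along the branch as far as the energy--momentum argument for orbital stability does, up to isolated speeds.

\begin{remark}
We do not prove that solutions are global. The estimates \eqref{orbital} and \eqref{decay} hold on the whole interval of existence, with constants independent of its length. For a global solution that is bounded in a Sobolev norm, compactness improves the convergence to strong local convergence in every weaker one. We also do not know whether the exceptional set in Theorem~\ref{branch}(b) is empty.
\end{remark}

\subsection{Idea of the proof}

Capillary waves leave the solitary wave in both directions and at unbounded speed, so the one-sided exponential weights of \cite{PW94,PS} are not available. Momentum, however, has the sign of the direction of travel, and so its flux is positive for both families. Alazard, Ifrim, and Tataru \cite{AIT} used this to prove local energy decay near the state of rest, for low Bond number and under an a priori bound. We derive an exact momentum identity relative to the wave, written in a nonlinear version of the good unknown of Alinhac (see \cite{LannesBook}). Every term in it is controlled by the energy, and a suitable multiplier makes the leading terms positive for arbitrarily steep perturbations. The steep part of the interface is split off in the spirit of \cite{FH}.

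The resulting inequality has a localized error. Bounding such errors by linear theory is the virial--Kato method, developed by Cuccagna, Maeda, and their collaborators for semilinear models and the Euler--Poisson system \cite{BCM,CDM}. We replace their smoothing estimates by a compactness lemma involving finitely many test functions, so the loss of derivatives in the equations does no harm.

For large $\beta$ the linearized problem converges to a system of Euler--Korteweg type. We pass to dual variables, as Martel \cite{Martel} did for gKdV and B\'ethuel, Gravejat, and Smets \cite{BGS} for the Gross--Pitaevskii equation, and find a virial that is a sum of squares at every amplitude. The use of analyticity in $c$ to reach all but a discrete set of speeds goes back to \cite{PW94,MW}.

\subsection{Plan of the article}
Section~\ref{formulation} rewrites the problem near a solitary wave, and Section~\ref{virialsec} proves the virial estimate. The hypotheses (H1)--(H3) are verified in Section~\ref{spectral}. The main results are proved in Section~\ref{proofs}.

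\section{Formulation near a solitary wave}\label{formulation}

\subsection{Nonlocal operators and surface variables}\label{surface}

Write $\nabla\Phi_\pm=(\partial_y\Psi_\pm,-\partial_x\Psi_\pm)$ with $\Psi_\pm=0$ on the walls. The two stream functions have the same trace $\Theta$ on the interface. Define $M_\pm(\eta)\Theta:=\mp\bn\cdot\nabla\Psi_\pm$ and $M:=\sum\rho_\pm M_\pm$. Then $\gamma:=M(\eta)\Theta$ is the derivative of the trace of $\rho_-\Phi_--\rho_+\Phi_+$, and \eqref{euler} takes the Hamiltonian form \cite{BB,CW}
\begin{equation}\label{system}
\partial_t\eta=-\Theta',\qquad \partial_t\gamma=-\Big(\g\eta-\sigma\sk(\eta)+\sum\mp\rho_\pm N(\Psi_\pm)\Big)',
\end{equation}
where $N(\Psi):=\frac12(\Psi_y^2-\Psi_x^2)-\eta'\Psi_x\Psi_y$. By a \emph{solution} we mean $u=(\eta,\gamma)\in C([0,T);H^{s+1/2}\times H^{s-1})$, for some $s>5/2$, with $-d_-<\eta<d_+$. This regularity is used only to justify identities. Solutions conserve
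\[
E=\tfrac12\jb{M(\eta)\Theta,\Theta}+\int\Big(\tfrac\g2\eta^2+\sigma(\jb{\eta'}-1)\Big)dx,\qquad P=\int\eta\gamma\,dx .
\]

If $\Psi$ is harmonic in $\Omega_\pm(\eta)$, then $\mathbb T(\Psi):=\nabla\Psi\otimes\nabla\Psi-\frac12|\nabla\Psi|^2\mathrm{Id}$ is divergence free. Suppose that $\Psi$ vanishes on the wall and that $Y$ is a vector field tangent to it. We obtain the Rellich identity
\begin{equation}\label{rellich}
\iint_{\Omega_\pm(\eta)}\nabla Y:\mathbb T(\Psi)=\mp\int\Big(Y_1\,[\Psi(x,\eta)]'\,\bn\cdot\nabla\Psi+(Y\cdot\bn)N(\Psi)\Big)dx .
\end{equation}

The symbol of $M_\pm(0)$ is $\m_\pm(k)=k\coth(d_\pm k)$. With $\m=\sum\rho_\pm\m_\pm$, the linear phase and group velocities are
\[
c_p=\sqrt{(\g+\sigma k^2)/\m},\qquad c_g=\partial_k(kc_p).
\]
Note that $\inf c_g\le\inf c_p$. Let $\Y^k:=\{f:\cosh(a_0x)f\in H^k\}$ for a sufficiently small $a_0>0$. For $A\in[1,\infty]$, put
\[
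w_A:=(1+x^2/A^2)^{-1},\qquad \|f\|_{s,A}:=\|w_A^{1/2}f\|_{H^s}.
\]
We use the following standard facts for smooth $\eta$. The operators $M_\pm(\eta)$ and $M(\eta)$ are positive, symmetric isomorphisms $H^s\to H^{s-1}$ and depend analytically on $\eta$. Harmonic extension is bounded $H^{1/2}\to H^1$ and $L^2\to L^2$. These bounds persist with the weights $\cosh(a_0x)$ and $w_A^{1/2}$, uniformly in $A$. To see this, flatten the domain and conjugate by the weight, which is a small perturbation once $a_0$ is small or $A$ is large.

\subsection{Traveling waves}

A \emph{solitary wave} of speed $c$ has $\Theta=c\eta_c$, where $0\ne\eta_c\in\bigcap_k\Y^k$. In terms of the relative stream functions $S_\pm:=\Psi^c_\pm-cy$, which vanish on the interface, it solves
\begin{equation}\label{steady}
F(\eta_c,c):=\g\eta_c-\sigma\sk(\eta_c)+\tfrac12\sum\mp\rho_\pm\big(|\nabla S_\pm|^2-c^2\big)=0 .
\end{equation}
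From now on $M_\pm=M_\pm(\eta_c)$. Define
\[
\cA(x,y):=\g y-\sigma\sk(\eta_c)(x)+\tfrac12\sum\mp\rho_\pm\big(|\nabla S_\pm(x,y)|^2-c^2\big),
\]
which vanishes on $y=\eta_c$. Let $a:=\cA_y$ and $b_\pm:=\partial_yS_\pm$, evaluated there, and $\sigma_c:=\sigma\jb{\eta_c'}^{-3}$. The map $F$ is the gradient of the augmented potential, and by \cite[Lemma 3.5]{CW} its derivative in $\eta$ is
\[
Q=-\partial_x\sigma_c\partial_x+a-\sum\rho_\pm b_\pm M_\pm b_\pm,\qquad a=\g+\sum\mp\rho_\pm b_\pm(b_\pm\eta_c')'.
\]

\begin{lemma}[Nearby waves]\label{family}
Let $\eta_*$ be a solitary wave with $0<c_*<\inf c_p$ and $\ker Q=\operatorname{span}\eta_*'$. Up to translation, the waves near $(\eta_*,c_*)$ form an analytic family $\eta_c$ with $\eta_c-\eta_*\perp\eta_*'$. For some $r_0>0$, the functions $\Psi^c_\pm$ extend harmonically to $\Omega_\pm(\eta_c\mp r_0)$. They are analytic in $c$, and all their derivatives decay exponentially.
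\end{lemma}

\begin{proof}
The essential spectrum of $Q$ is positive. The implicit function theorem, in $H^4$ or in $\Y^4$, therefore solves $F(\eta,c)+\nu\eta_*'=0$, $\jb{\eta-\eta_*,\eta_*'}=s$ by an analytic family $\eta(s,c)$, $\nu(s,c)$. Translation invariance gives $\jb{F(\eta,c),\eta'}=0$, so $\nu=0$. Put $\eta_c=\eta(0,c)$.

By uniqueness, $\eta_c(\cdot+\tau)=\eta(s,c)$, where $s$ solves the analytic ODE $\partial_\tau s=\jb{\eta(s,c)',\eta_*'}$ with $s(0)=0$. Hence $\eta_c$ and $M_\pm\eta_c$ extend holomorphically in $(x,c)$, with exponential decay, to a strip around the real $x$-axis. The map $x\mapsto x+i\eta_c(x)$ is conformal on a thinner strip. The complex velocity at $x+i\eta_c(x)$ equals $c(\mp M_\pm\eta_c+i\eta_c')/(1+i\eta_c')$, and this formula provides the extension.
\end{proof}

\subsection{Relative variables}

Fix $c$ near $c_*$, translate by $\xi$, and suppose that $|\zeta|<r_0$. The functions $\widetilde\Psi_\pm:=\Psi_\pm-\Psi^c_\pm$ are harmonic in $\Omega_\pm(\eta)$. On the \emph{perturbed} interface define
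\[
\vartheta_\pm:=\widetilde\Psi_\pm,\quad q_\pm:=\mp\bn\cdot\nabla\widetilde\Psi_\pm,\quad q:=\sum\rho_\pm q_\pm,\quad p:=\Theta-c\eta=\vartheta_\pm+S_\pm(x,\eta).
\]
With $\psi:=\sum\mp\rho_\pm\Phi^c_\pm$ we have $\gamma=q+[\psi(x,\eta)]'$. For a fixed state $u$, it follows that
\begin{equation}\label{params}
\partial_\xi\zeta=\zeta'+\eta_c',\quad \partial_\xi q=q'+[\psi_x(x,\eta)]',\quad \partial_c\zeta=-\partial_c\eta_c,\quad\partial_cq=-[\partial_c\psi(x,\eta)]'.
\end{equation}
The two bracketed derivatives are $O(e^{-a_0|x|}(1+|\zeta'|))$. Let
\[
\Xi:=\jb{\eta'}-\jb{\eta_c'}-\frac{\eta_c'\zeta'}{\jb{\eta_c'}}\eqsim\min\{|\zeta'|^2,|\zeta'|\},\qquad \mathcal H_c(u):=(E-cP)(u)-(E-cP)(U_c).
\]

\begin{lemma}[Exact identities]\label{exact}
In the frame moving with speed $c$, \eqref{system} is equivalent to
\begin{equation}\label{rel}
\partial_t\zeta=-p',\qquad\partial_tq=-B',
\end{equation}
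where
\[
B:=\cA(x,\eta)-\sigma\big(\sk(\eta)-\sk(\eta_c)\big)+\sum\rho_\pm\big(\partial_yS_\pm(x,\eta)\,q_\pm\mp N(\widetilde\Psi_\pm)\big).
\]
Moreover,
\begin{align}
\mathcal H_c(u)&=\sum\rho_\pm\Big(\frac12\iint_{\Omega_\pm(\eta)}|\nabla\widetilde\Psi_\pm|^2+\int S_\pm(x,\eta)q_\pm\Big)+\int\!\!\int_{\eta_c}^\eta\cA\,dy\,dx+\sigma\int\Xi,\label{relE}\\
P(u)-P(U_c)&=\int\zeta q+\int\eta_cq+\int\!\!\int_{\eta_c}^\eta\psi_x\,dy\,dx.\label{relP}
\end{align}
\end{lemma}

\begin{proof}
In each fluid,
\[
N(\Psi)-c\,\bn\cdot\nabla\Psi=N(S+\widetilde\Psi)-\tfrac12c^2=\tfrac12(|\nabla S|^2-c^2)-S_xp'+S_y\,\bn\cdot\nabla\widetilde\Psi+N(\widetilde\Psi).
\]
Since $\psi_y=\sum\pm\rho_\pm\partial_xS_\pm$, this gives $\partial_t\gamma=-(B+\psi_yp')'$. Also $\partial_t[\psi(x,\eta)]=-\psi_yp'$, and \eqref{rel} follows.

For \eqref{relE}, insert $\Psi=\Psi^c+\widetilde\Psi$ in $E-cP$. By Green's formula, the terms linear in $\widetilde\Psi$ sum to $\int Sq$. The terms containing only $\Psi^c$ differ from their values at $\eta_c$ by $\mp\int\!\int_{\eta_c}^\eta(\frac12|\nabla\Psi^c|^2-c\Psi^c_y)$. Finally, \eqref{relP} is Stokes' theorem for the form $y\,d\psi$ between the two interfaces.
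\end{proof}

\subsection{The linearized problem}\label{linear}

Let $\X:=H^1\times H^{1/2}$, complexified when necessary. For $v=(\zeta,p)\in\X$, the linearizations of $q_\pm$, $q$, and $B$ are
\[
q_\pm[v]=M_\pm(p-b_\pm\zeta),\qquad q[v]=\sum\rho_\pm q_\pm[v],\qquad B[v]=a\zeta-(\sigma_c\zeta')'+\sum\rho_\pm b_\pm q_\pm[v].
\]
With $\su:=\psi_x(x,\eta_c)$, the Hessian of $\mathcal H_c$ and the derivative of $P$ are
\[
H(v)=\jb{B[v],\zeta}+\jb{p,q[v]}=\jb{Q\zeta,\zeta}+\jb{Mp,p},\qquad \Lambda(v)=\int\big(\eta_c\,q[v]+\su\zeta\big).
\]
Differentiating the family of waves in $\xi$ and $c$ produces $v_0=(\eta_c',0)$ and $v_1=(\partial_c\eta_c,\eta_c)$. They satisfy
\begin{equation}\label{modes}
q[v_0]=\su',\quad B[v_0]=0,\quad \Lambda(v_0)=0,\qquad H(v_1,\cdot)=\Lambda,\quad\Lambda(v_1)=\tfrac{d}{dc}P(U_c).
\end{equation}
Let $\X_0:=\{v:\Lambda(v)=\jb{\zeta,\eta_c'}=0\}$, and consider the problem
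\begin{equation}\label{evp}
i\omega\zeta+p'=\mu\eta_c',\qquad i\omega q[v]+B[v]'=\mu\su'.
\end{equation}
An \emph{eigenfunction} is a solution $0\ne v\in\X$ with $\mu=0$. The hypotheses of Theorem~\ref{criterion} are as follows.
\begin{enumerate}[label=(H\arabic*)]
\item $0<c<\inf_kc_g(k)$.
\item $\ker Q=\operatorname{span}\eta_c'$, and $H(v)\gtrsim\|v\|_\X^2$ on $\X_0$.
\item There is no eigenfunction with $\omega\in\R\setminus\{0\}$.
\end{enumerate}
By \cite{GSS}, (H2) holds if $Q$ has one negative eigenvalue, a simple kernel, and $\frac d{dc}P(U_c)<0$. Conversely, (H2) implies $\frac d{dc}P(U_c)\neq0$, since otherwise $v_1$ plus a multiple of $v_0$ would be a nonzero element of $\X_0$ on which $H$ vanishes.

An eigenfunction with $\omega\neq0$ satisfies $i\omega\Lambda(v)=H(v,v_0)=0$. Adding a multiple of $v_0$ to it gives a nonzero solution of \eqref{evp} for some $\mu$.

\begin{lemma}[Rigidity]\label{rigid}
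Assume \textup{(H2)}. There is no eigenfunction with $\omega\notin\R$. If $v\in\X_0$ solves \eqref{evp} with $\omega=0$, then $v=0$. Under \textup{(H3)} the same is true for all real $\omega$.
\end{lemma}

\begin{proof}
For an eigenfunction, the equations give $\bar\omega H(v)=2\re(\omega\jb{q[v],p})$. If $\omega\notin\R$, then $H(v)=0$. Hence $v$ is a multiple of $v_0$, which is impossible. If $\omega=0$, then $p=\mu\eta_c$ and $B[v]=\mu\su$, so $H(v)=\mu\overline{\Lambda(v)}=0$. If $\omega\in\R\setminus\{0\}$, then $v-\frac{\mu}{i\omega}v_0$ vanishes by (H3), and $v\in\X_0$ forces $v=0$.
\end{proof}

\subsection{Perturbations of small energy}

Set
\[
\E_A:=\int w_Ae,\qquad \W_A:=\int w_A(\zeta^2+p^2),\qquad \E:=\E_\infty,\qquad \W:=\W_\infty .
\]
Integration in $y$ gives $p^2\lesssim e$, and $\|\zeta\|_{L^\infty}\lesssim\E^{1/2}$ when $\E\le1$. We assume from now on that
\begin{equation}\label{small}
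\E\le r^6,\qquad|c-c_*|\le r^3,\qquad 0<r\ll1 .
\end{equation}
Implied constants do not depend on $r$, $A$, or the solution. Let $z:=y-\eta_c(x)$. Fix a cutoff $\theta(y)$ that vanishes near the walls and equals $1$ wherever $|z|\le r_0$.

The interface need not be close to $\eta_c$ in $C^1$. The next lemma nevertheless associates an element of $\X$ to the perturbation. Let $\hat\vartheta_\pm:=\widetilde\Psi_\pm(x,\eta_c\pm r)$, and let $\Sigma_\pm$ be the thin layer between $\eta$ and $\eta_c\pm r$.

\begin{lemma}[Regularization]\label{reg}
There is $\hat v=(\hat\zeta,\hat p)\in\X$ with $q[\hat v]=\sum\rho_\pm M_\pm\hat\vartheta_\pm$ such that the following hold for all $A\in[1,\infty]$.
\begin{enumerate}[label=\rm(\alph*)]
\item $\|\hat\zeta\|_{1,A}+\|\hat p\|_{1/2,A}+\|\hat\vartheta_\pm\|_{1/2,A}\lesssim\E_A^{1/2}$.
\item Each of the quantities
\begin{gather*}
\|\zeta-\hat\zeta\|_{0,A},\quad\|\zeta'1_{|\zeta'|\le r}-\hat\zeta'\|_{0,A},\quad\|p-\hat p\|_{0,A},\quad\|\hat\vartheta_\pm-\hat p+b_\pm\hat\zeta\|_{0,A},\\
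\|q_\pm-q_\pm[\hat v]\|_{-1,A},\quad\|B-B[\hat v]\|_{-2,A}
\end{gather*}
is $O(\sqrt{r\E_A})$.
\item If $f(x,0)=0$ and $|\partial_x^i\partial_z^jf(x,z)|\lesssim w_A$ for $i\le1$, $j\le2$, $|z|\le r_0$, then
\[
\int f(x,\zeta)q_\pm=\jb{f_z(\cdot,0)\hat\zeta,q_\pm[\hat v]}+O(\sqrt r\,\E_A)=O\big(\W_A^{1/4}\E_A^{3/4}+\sqrt r\,\E_A\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf b:=\zeta'1_{|\zeta'|>r}$, so that $|\mathsf b|\le e/r$, and define
\[
\check\zeta(x):=\int_{-\infty}^xe^{-(x-s)/r^2}\mathsf b(s)\,ds,\qquad\ell:=e^{-|\cdot|/r^2}*|\mathsf b|,\qquad\hat\zeta:=\zeta-\check\zeta .
\]
Then $\hat\zeta'=\zeta'1_{|\zeta'|\le r}+r^{-2}\check\zeta$, $|\check\zeta|\le\ell\le r^5$, and $|\ell'|\le r^{-2}\ell$. Moreover,
\begin{equation}\label{ell}
\int w_A\ell\lesssim r\E_A,\qquad\int w_A(r^{-2}\ell)^2\lesssim r^2\E_A .
\end{equation}
This proves the claims about $\hat\zeta$.

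The bound on $\hat\vartheta_\pm$ is the trace theorem in $\Omega_\pm(\eta_c\pm r)$. Since $\Sigma_\pm$ has width at most $2r$, we have $\|\hat\vartheta_\pm-\vartheta_\pm\|_{0,A}^2\lesssim r\E_A$. Also $\vartheta_\pm=p-b_\pm\zeta+O(\zeta^2)$. Put
\[
\hat p:=M^{-1}\sum\rho_\pm M_\pm(\hat\vartheta_\pm+b_\pm\hat\zeta).
\]
As $M^{-1}M_\pm$ is bounded in $\|\cdot\|_{0,A}$ and $\|\cdot\|_{1/2,A}$, we obtain (a) and the first line of (b). Green's formula in $\Sigma_\pm$ gives
\[
\int\phi\,\big(q_\pm-M_\pm(\eta_c\pm r)\hat\vartheta_\pm\big)=\iint_{\Sigma_\pm}\phi'\,\partial_x\widetilde\Psi_\pm\qquad\text{for }\phi=\phi(x).
\]
Because $M_\pm(\eta_c\pm r)=M_\pm+O(r)$, the bound on $q_\pm-q_\pm[\hat v]$ follows.

For (c), let $\check Z:=\max\{-\ell,\min\{\ell,z-\hat\zeta\}\}$. This function equals $\check\zeta$ on the interface and satisfies $|\nabla\check Z|\lesssim1_{|z-\hat\zeta|<\ell}+|\ell'|$. Thus $f(x,\zeta)-f_z(x,0)\hat\zeta$ is the trace of
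\[
K:=\theta\,\big(f(x,\hat\zeta+\check Z)-f_z(x,0)\hat\zeta\big).
\]
We have $|\nabla K|\lesssim w_A(\ell+|\nabla\check Z|+r|\hat\zeta|+r|\hat\zeta'|)$, so $\iint w_A^{-1}|\nabla K|^2\lesssim r\E_A$ by \eqref{ell}. Hence $\int Kq_\pm=\iint\nabla K\cdot\nabla\widetilde\Psi_\pm=O(\sqrt r\,\E_A)$, and the first equality follows from (b). The second follows by interpolating $\|\hat\zeta\|_{1/2,A}$.

It remains to test $B-B[\hat v]$ against $\phi$ with $\|w_A^{-1/2}\phi\|_{H^2}\le1$, so that $|\phi|+|\phi'|\lesssim w_A^{1/2}$. We have $\cA(x,\eta)=a\hat\zeta+O(\zeta^2+\ell)$ and
\[
\sigma\Big(\frac{\eta'}{\jb{\eta'}}-\frac{\eta_c'}{\jb{\eta_c'}}\Big)=\sigma_c\hat\zeta'+O\big(r|\zeta'|1_{|\zeta'|\le r}+r^{-2}\ell+e/r\big).
\]
Next, $\int\phi(\partial_yS_\pm(x,\eta)-b_\pm)q_\pm=O(\E_1)$ by (c), and $\int\phi N(\widetilde\Psi_\pm)=O(\int w_A^{1/2}e)$ by \eqref{rellich} with $Y=(0,\theta\phi)$. Since $\int w_A^{1/2}e\le r^3\E_A^{1/2}$, all these errors are $O(\sqrt{r\E_A})$.
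\end{proof}

The parameters $c,\xi$ will be chosen so that
\begin{equation}\label{orth}
\int\eta_c'\zeta=0,\qquad P(u)-P(U_c)=\int\zeta q .
\end{equation}
By \eqref{relP} and Lemma~\ref{reg}, these conditions imply
\begin{equation}\label{orthhat}
|\jb{\hat\zeta,\eta_c'}|+|\Lambda(\hat v)|\lesssim\sqrt{r\E_1}.
\end{equation}

\begin{lemma}[Energy]\label{energy}
We have $|\mathcal H_c(u)|\lesssim\E$. If \textup{(H2)} and \eqref{orth} hold, then $\mathcal H_c(u)\gtrsim\E$.
\end{lemma}

\begin{proof}
By \eqref{relE} and Lemma~\ref{reg}(c), $|\mathcal H_c|\lesssim\E$ and $\mathcal H_c\ge C^{-1}\E-C\W$. For a second lower bound, discard from \eqref{relE} the nonnegative contributions of $\Sigma_\pm$ and of $\{|\zeta'|>r\}$. The remaining Dirichlet integrals equal $\jb{M_\pm\hat\vartheta_\pm,\hat\vartheta_\pm}+O(r\E)$.

Write $\hat\vartheta_\pm=\hat p-b_\pm\hat\zeta+\epsilon_\pm$. Since $\sum\rho_\pm M_\pm\epsilon_\pm=0$, the cross terms add up to $-\sum\rho_\pm\jb{\epsilon_\pm,M_\pm(b_\pm\hat\zeta)}=O(\sqrt r\,\E)$. Therefore
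\[
\mathcal H_c\ge\tfrac12H(\hat v)-C\sqrt r\,\E\ge C^{-1}\W-C\sqrt r\,\E,
\]
by (H2) and \eqref{orthhat}. A combination of the two lower bounds proves the lemma.
\end{proof}

\section{The virial estimate}\label{virialsec}

In this section a dot denotes the derivative along \eqref{rel}, with $c$ held fixed.

\begin{proposition}[Virial estimate]\label{virial}
Assume \textup{(H1)} and \eqref{small}, and that $\|\eta_{c_*}'\|_{L^\infty}\le1/5$ or $\|\zeta'\|_{L^\infty}\le2$. There are functionals $\I_A$, $1\le A<\infty$, and a constant $A_0$ such that
\begin{gather}
|\I_A|\lesssim A\E,\qquad|\partial_\xi\I_A|\lesssim\E_1^{1/2}+\E_A,\qquad|\partial_c\I_A|\lesssim\E^{1/2},\label{Ibounds}\\
\dot\I_A\ge C^{-1}\E_A-C\W_A,\label{Ihigh}\\
\dot\I_A\ge C^{-1}\E_A-C\E_1\qquad\text{if }A\ge A_0.\label{Ifar}
\end{gather}
In addition, $(\int\zeta q)^{\displaystyle\cdot}=O(\E_1)$.
\end{proposition}

\begin{proof}
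Write $w=w_A$. We call a function \emph{localized} if it decays exponentially with all its derivatives, uniformly in $A$.

\emph{Step 1: the multipliers.} Let $\tau,\nu$ be the unit tangent and normal to $y=\eta_c$, and put
\[
m:=\frac1{\jb{\eta_c'}}\int_0^xw\jb{\eta_c'}\,dx,\qquad\chi:=mz+\tfrac12m_2z^2,\qquad Y:=\big(\chi_y,\ \theta\,(\tfrac34wz-\chi_x)\big).
\]
On $y=\eta_c$ we have $Y=m\jb{\eta_c'}\tau$, $\tau\cdot\partial_\tau Y=w$, and $\operatorname{div}Y=\frac34w$. The function $m_2(x)$ adds $m_2\jb{\eta_c'}^2$ to $\tau\cdot\partial_\nu Y$ and does not affect the other entries of $\nabla Y$ there. We may therefore choose it, localized, so that
\begin{equation}\label{jet}
\operatorname{sym}\nabla Y=w\,(\tau\otimes\tau-\tfrac14\nu\otimes\nu)\qquad\text{on }y=\eta_c .
\end{equation}
All derivatives of $Y$ are $O(w)$. Up to localized terms, $Y_2=-\frac14wy\theta$ and $\nabla Y_1=(w,0)$.

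Next, the even function
\[
\alpha_0(k):=\frac{k\,\partial_k\m}{2\m}+\frac{k\,\partial_kc_p}{2c_p}
\]
vanishes at $0$ and tends to $3/4$ at infinity. By (H1), $c_1:=\inf(c_g-c)/c_p>0$. Choose a smooth even $\alpha$ with $\alpha(0)=0$, $|\alpha-\alpha_0|\le c_1/4$, and $\varkappa:=\frac34-\alpha\in C_c^\infty$. Let $\mathcal K$ be the Fourier multiplier with symbol $\alpha(k)/(ik)$. It has order $-1$ and a rapidly decaying kernel. Define
\[
\I_A:=\int\chi(x,\eta)\,q+\int w\,\zeta\,\mathcal Kq .
\]
We have $|m|\lesssim\min\{A,|x|\}$ and $\partial_cm=O(1)$, and by \eqref{params},
\[
\partial_\xi\int\chi q=-\int\chi_xq+\int\chi\,[\psi_x(x,\eta)]'.
\]
So \eqref{Ibounds} follows from \eqref{params} and Lemma~\ref{reg}.

\emph{Step 2: the identity.} On the interface, $Y\cdot\bn=\frac34w\zeta-[\chi(x,\eta)]'$. Hence \eqref{rel} gives
\[
\dot\I_A=\int\Big(-Y_1p'q-(Y\cdot\bn)B+\tfrac34wpq\Big)+J_5,\qquad J_5:=\int\big(w'p\,\mathcal Kq-wp\,\varkappa(D)q+w\zeta\,\varkappa(D)B\big).
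\]
Insert $p=\vartheta_\pm+S_\pm(x,\eta)$ and the formula for $B$. The terms $\eta'Y_1\partial_yS_\pm\,q_\pm$, which are not controlled by the energy, cancel. Using \eqref{rellich} and Green's formula, we arrive at $\dot\I_A=J_1+\dots+J_5$, where
\begin{gather*}
J_1=\sum\rho_\pm\iint_{\Omega_\pm(\eta)}\Big(\tfrac34w|\nabla\widetilde\Psi_\pm|^2-\nabla Y:\mathbb T(\widetilde\Psi_\pm)+\tfrac34w'\widetilde\Psi_\pm\partial_x\widetilde\Psi_\pm\Big),\\
J_2=\sigma\int(Y\cdot\bn)\big(\sk(\eta)-\sk(\eta_c)\big),\qquad J_3=\sum\rho_\pm\int f_\pm(x,\eta)\,q_\pm,\qquad J_4=-\int(Y\cdot\bn)\cA(x,\eta),
\end{gather*}
and $f_\pm:=\frac34wS_\pm-Y\cdot\nabla S_\pm$.

Since $Y$ is tangent to $y=\eta_c$, the function $f_\pm$ vanishes there. It equals $-cwz$ up to localized terms, and Lemma~\ref{reg}(c) applies to $J_3$. In the coordinates $(x,z)$,
\begin{equation}\label{J4}
J_4=-\int(Y_2-\eta_c'Y_1)\cA(x,\zeta)\,dx-\int\!\!\int_0^\zeta\partial_x(Y_1\cA)\,dz\,dx=-\frac\g4\int w\zeta^2+O(\W_1).
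\end{equation}

To treat $J_2$, let $\bt:=(1,\eta')$ and integrate by parts along the interface. This gives $J_2=\mathrm{const}+\sigma\int\Gamma(x,\zeta,\zeta')$, where
\[
\Gamma:=-\frac{\bt\cdot(\nabla Y)\bt}{|\bt|}-(Y\cdot\bn)\sk(\eta_c).
\]
Write $\Gamma=\Gamma_0(x,\zeta)+\Gamma_1(x,\zeta)\zeta'+\Gamma_2$, with $\Gamma_2$ the Taylor remainder in $\zeta'$. The first two terms integrate to $\int G(x,\zeta)$, where $G=\Gamma_0-\int_0^z\partial_x\Gamma_1$ and $G_{zz}=-\frac14w''$ up to localized terms. On smooth perturbations $J_2$ vanishes to second order, so the constant and linear parts of this expansion are zero.

Next, $\Gamma_2(x,\zeta,\zeta')=\Gamma_2(x,0,\zeta')+O(w|\zeta|\Xi)$. Let $\phi$ be the angle between $\bt$ and $\tau$, so that $\Xi=|\bt|(1-\cos\phi)$. By \eqref{jet},
\[
\Gamma_2(x,0,\zeta')=w|\bt|\big(\cos\phi-\cos^2\phi+\tfrac14\sin^2\phi\big)=\tfrac14w\,\Xi\,(1+5\cos\phi).
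\]
In total,
\begin{equation}\label{J2}
J_2=\frac\sigma4\int w\,\Xi\,(1+5\cos\phi)+O\big(A^{-2}\W_A+\W_1+r\E_A\big).
\end{equation}
Always $\cos\phi\ge-|\eta_c'|/\jb{\eta_c'}$, and $\cos\phi\ge0$ when $|\zeta'|\le2$. Under either hypothesis, therefore, $1+5\cos\phi\gtrsim1$.

The same computation with $w=0$, $m=1$, $m_2=0$ evaluates $(\int\zeta q)^{\displaystyle\cdot}$. In that case $\nabla Y$, $f_\pm$, $\Gamma$, and $\partial_x\cA$ are localized, so the result is $O(\E_1)$.

\emph{Step 3: proof of \eqref{Ihigh}.} By \eqref{jet}, on $y=\eta_c$ the quadratic form in $\nabla\widetilde\Psi$ that appears in $J_1$ equals
\[
w\big(\tfrac18(\partial_\tau\widetilde\Psi)^2+\tfrac{11}8(\partial_\nu\widetilde\Psi)^2\big).
\]
It is thus at least $\frac1{16}w|\nabla\widetilde\Psi|^2$ on a fixed neighborhood $|z|\le r_1$. The $L^2$ bound for harmonic extension and interior estimates give
\[
\iint w\widetilde\Psi_\pm^2+\iint_{|z|>r_1}w|\nabla\widetilde\Psi_\pm|^2\lesssim\|\hat\vartheta_\pm\|_{0,A}^2+r\E_A\lesssim\W_A+r\E_A .
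\]
Lemma~\ref{reg} bounds $J_3$, and shows that $|J_5|\lesssim(\W_A\E_A)^{1/2}$. Together with \eqref{J4} and \eqref{J2}, this proves \eqref{Ihigh}.

\emph{Step 4: proof of \eqref{Ifar}.} Let $\mathsf d:=(\sqrt r+A^{-1})\E_A^{1/2}+\E_1^{1/2}$, and write $\approx$ for equality up to $O(\mathsf d\,\E_A^{1/2})$. Set
\[
Z:=w^{1/2}\hat\zeta,\qquad T_\pm:=w^{1/2}\hat\vartheta_\pm,\qquad T:=\m(D)^{-1}\sum\rho_\pm\m_\pm(D)T_\pm .
\]
Pull $w^{1/2}\widetilde\Psi_\pm$ back from $\Omega_\pm(\eta_c\pm r)$ to the flat layer by a map affine in $y$. The result solves Laplace's equation up to an $O(\mathsf d)$ error in $H^{-1}$. It therefore lies within $O(\mathsf d)$ in $H^1$ of the flat harmonic extension of $T_\pm$. The same argument and Lemma~\ref{reg} show that, up to $O(\mathsf d)$,
\begin{gather*}
T_\pm=T,\quad w^{1/2}p=T-cZ\quad\text{in }L^2,\\
w^{1/2}q[\hat v]=\m(D)T,\quad w^{1/2}B[\hat v]=(\g+\sigma D^2)Z-c\,\m(D)T\quad\text{in }H^{-1}.
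\end{gather*}
It follows that
\[
J_3\approx-c\jb{Z,\m(D)T},\qquad J_4\approx-\tfrac\g4\|Z\|^2,\qquad J_5\approx\jb{Z,\varkappa(D)(\g+\sigma D^2)Z}-\jb{T,(\varkappa\m)(D)T}.
\]
Discarding $\{|\zeta'|>r\}$ in \eqref{J2} gives $J_2\ge\frac34\sigma\|Z'\|^2-C\mathsf d\,\E_A^{1/2}$.

In $J_1$ we discard $\Sigma_\pm$, where the leading form is positive. Up to the allowed error, what remains is the integral over the flat layers of
\[
\tfrac34|\nabla\Psi|^2+\tfrac12\big(1+\tfrac14\partial_y(y\theta)\big)(\Psi_y^2-\Psi_x^2),
\]
where $\Psi$ is the harmonic extension of $T_\pm$. Since $\int(\Psi_y^2-\Psi_x^2)\,dx$ is independent of $y$, the term with $\theta$ drops out. The integral is then the quadratic form in $T_\pm$ with symbol $\frac34\m_\pm+\frac12(\m_\pm-k\partial_k\m_\pm)$. The second part of this symbol is bounded, so in it we may replace $T_\pm$ by $T$. For the first part, $\sum\rho_\pm\m_\pm|\widehat T_\pm|^2\ge\m|\widehat T|^2$ by convexity.

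Adding up, $\dot\I_A+C\mathsf d\,\E_A^{1/2}$ is bounded below by the integral in $k$ of
\[
\Big(\frac{\m-k\partial_k\m}2+\alpha\m\Big)|\widehat T|^2-c\,\m\re\widehat Z\overline{\widehat T}+\Big(\frac{\g+3\sigma k^2}2-\alpha(\g+\sigma k^2)\Big)|\widehat Z|^2 .
\]
For $\alpha=\alpha_0$ this expression equals
\[
\frac\m2\Big(\frac{c_g}{c_p}\big(|\widehat T|^2+c_p^2|\widehat Z|^2\big)-2c\re\widehat Z\overline{\widehat T}\Big)\ge\frac{c_1\m}2\big(|\widehat T|^2+c_p^2|\widehat Z|^2\big),
\]
and replacing $\alpha_0$ by $\alpha$ costs at most half of the right-hand side. Thus $\dot\I_A\ge C^{-1}\W_A-C\mathsf d\,\E_A^{1/2}$. Adding a large multiple of this to \eqref{Ihigh} gives \eqref{Ifar} for large $A$ and small $r$.
\end{proof}

\section{Spectral analysis}\label{spectral}

\subsection{Long-wave rescaling}

In Sections 4.1--4.3 we use units in which $c=\rho_-=d_+=1$, so that $\g=\lambda$ and $\sigma=\beta$. The expansion
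\[
k\coth(dk)=\frac1d+\frac2d\sum_{n\ge1}\frac{k^2}{k^2+(n\pi/d)^2}
\]
shows that $\m$ is a concave function of $k^2$, with value $\lambda_0$ and slope $\beta_0$ at the origin. Hence $\m\le\lambda_0+\beta_0k^2$, and the derivative of $c_p^2$ with respect to $k^2$ is at least $(\beta\lambda_0-\lambda\beta_0)/\m^2$. Consequently,
\begin{equation}\label{H1}
\beta/\lambda>\beta_0/\lambda_0\ \text{ and }\ \lambda>\lambda_0\quad\Longrightarrow\quad k\partial_kc_p\ge0\ \text{ and (H1).}
\end{equation}

We now take $\eps x$ as the horizontal variable and rescale $\omega$ accordingly. We consider families of waves $\eta=\eps^j\tilde\eta_\eps$, $j\in\{0,1,2\}$, such that $\tilde\eta_\eps\to\tilde\eta$ in every $\Y^k$ as $\eps\to0$. Constants are now independent of $\eps$.

Let $\h_\pm:=d_\pm\mp\eta$, and flatten each layer using $z=(d_\pm\mp y)/\h_\pm\in(0,1)$. Then $G:=\Psi_\pm-z\eta$ vanishes at $z=0,1$ and solves
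\[
\eps^2\Big(\partial_x-\frac{z\h'}\h\partial_z\Big)^2G+\frac{G_{zz}}{\h^2}=-\eps^2z\h\Big(\frac\eta\h\Big)''.
\]
The weighted $H^2$ estimate, with $k$ tangential derivatives, gives $\|G_z(\cdot,1)\|_{\Y^k}\lesssim\eps^2\|\eta\|_{\Y^{k+2}}$ on bounded sets. Writing $\sM$ for $\sM(\eta)=\sum\rho_\pm/\h_\pm$, we conclude that
\begin{equation}\label{coeffs}
b_\pm+\frac{d_\pm}{\h_\pm},\qquad a-\lambda,\qquad M_\pm\eta-\frac\eta{\h_\pm},\qquad\su-\sM\eta\qquad\text{are }O(\eps^{j+2})\text{ in }\Y^k .
\end{equation}

The eigenvalue problem is governed by the Hermitian form $\cL(v,v^\sharp):=\jb{B[v],\zeta^\sharp}-\jb{q[v],p^\sharp}$. On the diagonal,
\begin{equation}\label{lagr}
\cL(v)=\int\Big(\frac{\eps^2\beta|\zeta'|^2}{\jb{\eps\eta'}^3}+a|\zeta|^2\Big)-\sum\rho_\pm\jb{M_\pm f_\pm,f_\pm},\qquad f_\pm:=p-b_\pm\zeta,
\end{equation}
and $H(v)=\cL((\zeta,0))-\cL((0,p))$. By Dirichlet's principle,
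\begin{equation}\label{dirichlet}
\jb{M_\pm f,f}=\min\iint(\mathcal X+\mathcal Z),\qquad\mathcal X:=\eps^2\h\Big|K_x-\frac{z\h'}\h K_z\Big|^2,\quad\mathcal Z:=\frac{|K_z|^2}\h,
\end{equation}
where the minimum is over $K$ with $K|_{z=0}=0$ and $K|_{z=1}=f$. This is comparable to $\|f\|_\eps^2:=\int\jb{\eps k}|\widehat f|^2$. Equivalently,
\begin{equation}\label{R}
\jb{M_\pm f,f}=\int\frac{|f|^2}\h+R(f),\qquad R(f):=\min\iint\Big(\mathcal X+\frac{|K_z-f|^2}\h\Big)\lesssim\eps^2\|f\|_{H^1}^2 .
\end{equation}

Let $m(x)$ have bounded derivatives and flow $\varphi_s$, and put $U_sv:=(\varphi_s'\,\zeta\circ\varphi_s,\ p\circ\varphi_s)$. After a change of variables, $\cL(U_sv)$ depends on $s$ only through the coefficients in \eqref{lagr} and \eqref{dirichlet}. It is therefore differentiable in $s$ as a bounded form, and the derivative of the minimum is found by differentiating the integrand at the minimizer. Denote by $\cL_m$ and $\Lambda_m$ the derivatives of $\cL(U_s\,\cdot)$ and $\Lambda(U_s\,\cdot)$ at $s=0$.

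\begin{lemma}[Dilation identity]\label{dilation}
Let $v\in\X$ solve \eqref{evp} with $\omega\in\R\setminus\{0\}$. Then $v^\circ:=(\zeta,p-\mu\eta)$ belongs to $\X_\omega:=\{v\in\X:i\omega\zeta+p'=0\}$, and
\[
\cL(v^\circ,v^\sharp)=\mu\overline{\Lambda(v^\sharp)}\quad\text{for all }v^\sharp\in\X_\omega,\qquad\cL_m(v^\circ)=2\re\big(\bar\mu\Lambda_m(v^\circ)\big).
\]
\end{lemma}

\begin{proof}
Pair the second equation of \eqref{evp} with $p^\sharp$ to get $\cL(v,v^\sharp)=\mu\jb{\su,\zeta^\sharp}$. Since $\cL((0,\eta),v^\sharp)=-\jb{\eta,q[v^\sharp]}$, the first identity follows. The group $U_s$ preserves $\X_\omega$, so
\[
\cL(U_sv^\circ,U_sU_{-s}v^\circ)-\cL(v^\circ,U_{-s}v^\circ)=\bar\mu\Lambda(U_sv^\circ)-\mu\overline{\Lambda(U_{-s}v^\circ)}.
\]
Take the real part, divide by $s$, and let $s\to0$.
\end{proof}

\subsection{Large amplitude}

Here $j=0$, $\beta=\eps^{-2}$, and $\varrho,h,\lambda$ are fixed. The limiting profile $\tilde\eta$ is the even homoclinic solution of
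\begin{equation}\label{ode}
(\eta')^2=\eta^2\big(\lambda-\sM(\eta)\big),\qquad\eta(0)=y_\lambda .
\end{equation}

\begin{proposition}\label{largeprop}
Suppose that $d\Pi/d\lambda>0$. For small $\eps$ there are even solitary waves converging to $\tilde\eta$ in every $\Y^k$, and they satisfy \textup{(H1)--(H3)}.
\end{proposition}

\begin{proof}
\emph{Step 1: existence, \textup{(H1)}, and \textup{(H2)}.} On the interface $|\nabla S_\pm|^2=b_\pm^2\jb{\eps\eta'}^2$. The estimate for $G$ above shows that $F:\Y^{k+2}\to\Y^k$ converges near $\tilde\eta$ to
\[
F_0(\eta)=\lambda\eta-\eta''+\tfrac12\sum\mp\rho_\pm\big(d_\pm^2/\h_\pm^2-1\big).
\]
That estimate also holds for complex $\eta$ near $\tilde\eta$, so the convergence is in $C^1$. The equation $F_0=0$ has the first integral \eqref{ode}. Its linearization
\[
L=-\partial_x^2+\lambda-\sum\rho_\pm d_\pm^2/\h_\pm^3
\]
has kernel spanned by $\tilde\eta'$ and exactly one negative eigenvalue, by Sturm's theorem. The implicit function theorem in even functions gives the waves, and \eqref{H1} gives (H1).

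Let $\sN:=\sum\rho_\pm d_\pm/\h_\pm^2$. By \eqref{coeffs} and \eqref{R}, the limiting linearized problem has
\[
q=\sM p+\sN\zeta,\qquad B=L\zeta-\sN p,\qquad\su=\sM\tilde\eta,\qquad H_0(v)=\jb{L\zeta,\zeta}+\int\sM|p|^2,
\]
and we write $\Lambda_0$ for the limit of $\Lambda$. At speed $c$, the limiting wave has momentum $c\int\sM\eta^2=2\Pi(\lambda/c^2)$, which has negative derivative at $c=1$. The relations \eqref{modes} also hold in the limit. So $H_0$ is coercive in $H^1\times L^2$ on $\{\Lambda_0(v)=\jb{\zeta,\tilde\eta'}=0\}$, by \cite{GSS}.

Since $R\ge0$, we have $H\ge H_0-o(1)(\|\zeta\|_{H^1}^2+\|p\|^2)$. Thus $H$ is coercive on $\X_0$, first in $H^1\times L^2$ and then in $\X$. Also $Q\to L$ as forms on $H^1$, so $\ker Q$ is simple. This is (H2).

\emph{Step 2: high frequencies.} Let $v$ be an eigenfunction with $\omega\in\R\setminus\{0\}$. Put $\chi:=ip/\omega$, so that $\chi'=\zeta$, and $\mathsf K^2:=\|\zeta\|_{H^1}^2+\|p\|_\eps^2$. For $|\omega|\ge1$,
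\[
\|\zeta\|^2\le|\omega|^{-1}\|p\|\|\zeta'\|,\qquad\text{and hence}\qquad\|\zeta\|_\eps+\|\chi\|_\eps\lesssim|\omega|^{-1/4}\mathsf K .
\]
Let $m$ solve $m'=1+C_0x\jb x^{-4}m$ with $m(0)=0$. Then $m'\ge1$, and all derivatives of $m$ are bounded. Since $\h_\pm$ is even, we have $|m\h_\pm'/\h_\pm|\le\frac12m'$ if $C_0$ is large.

Put $\tilde m_\pm:=m'-m\h_\pm'/\h_\pm$, $n:=2m'$, and $v^\sharp:=((n\chi)',np)\in\X_\omega$. Evaluate $\mathcal X$ and $\mathcal Z$ at the minimizers $K$ for $f_\pm$. Up to errors $O((\eps+|\omega|^{-1/4})\mathsf K^2)$,
\begin{align*}
\cL_m(v)&=\int3m'|\zeta'|^2+\sum\rho_\pm\iint\tilde m_\pm(\mathcal Z-\mathcal X),\\
\re\cL(v,v^\sharp)&=\int n|\zeta'|^2-\sum\rho_\pm\iint n(\mathcal X+\mathcal Z).
\end{align*}
In the second line we used $nK$ as a test function in \eqref{dirichlet}. Both left-hand sides vanish by Lemma~\ref{dilation} with $\mu=0$. The difference of the right-hand sides is at least $C^{-1}\mathsf K^2$ for large $|\omega|$, because $n\pm\tilde m\ge\frac12m'$. Thus $|\omega|$ is bounded independently of $\eps$.

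\emph{Step 3: compactness.} Suppose that (H3) fails along a sequence $\eps\to0$. We obtain solutions $v\in\X_0$ of \eqref{evp} with bounded $\omega$ and $\|\zeta\|_{H^1}+\|p\|=1$. Let $\mathcal N:=\|\jb x^{-1}v\|_{L^2}$. Pairing the first equation with $\eta'$ gives $|\mu|\lesssim\mathcal N$. That equation then bounds $p$ in $H^1$.

Take $m=x$ in Lemma~\ref{dilation}. The contribution of $R$ is $O(\eps^2)$. The variable parts of the coefficients and the right-hand side contribute $O(\mathcal N^2+\eps^2)$. Therefore
\[
\int\Big(3|\zeta'|^2+(\lambda-\lambda_0)|\zeta|^2+\lambda_0|p-\mu\eta|^2\Big)\lesssim\mathcal N^2+\eps^2,
\]
and so $\mathcal N\gtrsim1$. A subsequence converges weakly in $H^1\times H^1$ to a \emph{nonzero} solution $v$ of the limiting form of \eqref{evp}, with real $\omega$ and $\Lambda_0(v)=\jb{\zeta,\tilde\eta'}=0$. As this is a system of ODEs, $v$ lies in every $H^k$.

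\emph{Step 4: the dual virial.} Write $\eta$ for $\tilde\eta$. We have $L\eta'=0$ and $(\sM\eta)'=\sN\eta'$. The terms with $\mu$ therefore drop out of the equations for $(p,B)$, and the real and imaginary parts of $e^{i\omega t}(p,B)$ solve
\[
\sM\partial_tp=-B'+\sN p',\qquad\partial_tB=-Lp'-\sN\partial_tp .
\]
Let $\sw:=-\eta'/\eta$. By \eqref{ode}, $\sw^2=\lambda-\sM$, and so
\[
\sM'=-2\sw\sw'=\sw(\sM-\sN),\qquad\sw'=\tfrac12\eta\,\partial_y\sM(\eta)>0 .
\]
The inequality holds because $\sM$ is strictly convex in $y$ and $y_\lambda\partial_y\sM(0)\ge0$. Put $\pi_1:=B-\sM p$ and $\pi_2:=p'+\sw p$. Then $\sM\partial_tp=-\pi_1'-(\sM-\sN)\pi_2$, and
\[
\frac d{dt}\int\Big(\sw pB-\tfrac12\sM'p^2\Big)=\int\sw\pi_1\partial_tp-\int\sw pLp'.
\]
Writing $L=-\partial_x^2+V$, the relation $L\eta'=0$ reads $\sw V=\sw^3-3\sw\sw'+\sw''$. Integrating by parts then gives $-\int\sw pLp'=\frac32\int\sw'\pi_2^2$. Consequently,
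\begin{equation}\label{squares}
\frac d{dt}\int\Big(\sw pB-\tfrac12\sM'p^2\Big)=\int\sw'\Big(\frac{\pi_1^2}{2\sM}+\Big(\frac{\sw\pi_1}\sM+\pi_2\Big)^2+\frac{\pi_2^2}2\Big).
\end{equation}
Summed over the real and imaginary parts, the functional on the left is independent of $t$. Hence $\pi_1=\pi_2=0$, that is, $(p,B)=C(\eta,\su)$ for a constant $C$. But then $H_0(v)=C\overline{\Lambda_0(v)}=0$, and $v=0$ by Step 1. This contradiction proves (H3).
\end{proof}

\subsection{Small amplitude}\label{smallsec}

Now $\lambda=\lambda_0+\eps^2$, $j\in\{1,2\}$, and $(\varrho,h,\beta)$ converges to a limit with $\beta>\beta_0$. We assume that $\eps^{j-2}(\varrho-h^{-2})\to\kappa$. In the KdV case $j=2$, we take $\kappa\ne0$ and $\nu=0$. In the Gardner case $j=1$, we take $\nu=\varrho+h^{-3}$. The limiting profile is
\[
\tilde\eta=\frac2{\kappa\pm\sqrt{\kappa^2+4\nu}\,\cosh(x/\sqrt{\beta-\beta_0})},
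\]
with the sign of $\kappa$ when $\nu=0$. Families with $\tilde\eta_\eps\to\tilde\eta$ were constructed by Nilsson \cite{Nilsson}, see \cite[Theorem 2.11 and Remark 2.12]{CW}, and for one fluid by Amick and Kirchg\"assner \cite{AK}. We use only this convergence. Let
\[
L:=-(\beta-\beta_0)\partial_x^2+1-3\kappa\tilde\eta-6\nu\tilde\eta^2 .
\]

\begin{lemma}\label{gardner}
The operator $L$ has a negative eigenvalue and is positive definite on $\{\tilde\eta,\tilde\eta'\}^\perp$. For $\Omega\in\R\setminus\{0\}$, the equation $(LZ)'=i\Omega Z$ has no nonzero solution in $H^1$.
\end{lemma}

\begin{proof}
Scale so that $\beta-\beta_0=1$. By Sturm's theorem, $L$ has one negative eigenvalue and kernel spanned by $\tilde\eta'$. The corresponding solutions of $(\eta')^2=t\eta^2-\kappa\eta^3-\nu\eta^4$ satisfy $\frac d{dt}\int\eta^2=4\sqrt t/(\kappa^2+4\nu t)>0$. Positivity follows from \cite{GSS}.

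The function $W:=\tilde\eta'/\tilde\eta$ satisfies $W^2=1-\kappa\tilde\eta-\nu\tilde\eta^2$, and $L=-\partial_x^2+1+6W'$. Comparing powers of $s$, one checks that
\[
y_s:=e^{sx}\big(s^2+2sW+1-\kappa\tilde\eta\big)\qquad\text{solves}\qquad Ly_s'=(s-s^3)y_s .
\]
(For KdV and mKdV such formulas are in \cite{PW92}.) The three roots of $s-s^3=i\Omega$ differ from $0$ and $\pm1$, and have negative, zero, and positive real part. Since $y_s'\sim s(s\mp1)^2e^{sx}$ as $x\to\pm\infty$, the functions $y_s'$ form a basis of solutions, and no nontrivial combination of them is in $L^2$.
\end{proof}

\begin{proposition}\label{smallprop}
For small $\eps$, these waves satisfy \textup{(H1)--(H3)}.
\end{proposition}

\begin{proof}
(H1) follows from \eqref{H1}. Put $\tn v^2:=\eps^2\|\zeta\|_{H^1}^2+\|p\|_\eps^2$, and take $m=x$ throughout.

\emph{Step 1: expansion.} We mark quantities at $\eta=0$ by a superscript $0$. The integrand in \eqref{R} and its dilation derivative differ from their flat versions by $O(\eps)(\eps^2|K_x|^2+|K_z-f|^2+\eps^2|f|^2)$. Hence, with $\|f\|_*^2:=R^0(f)+\eps^2\|f\|^2$, the minimizers differ by $O(\eps)\|f\|_*$ in the energy norm. It follows that $R-R^0$ and its dilation derivative are $O(\eps)\|f\|_*^2$. Since $\|f_\pm\|_*\lesssim\tn v$, \eqref{coeffs} gives
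\begin{equation}\label{expand}
\cL(v)=\cL^0(v)+\int\big(V_1|\zeta|^2+2V_2\re\zeta\bar p\big)+O(\eps)\tn v^2,
\end{equation}
and this expansion may be differentiated along the dilation. Here
\[
V_1=\lambda_0-\sum\frac{\rho_\pm d_\pm^2}{\h_\pm^3}=-\eps^2\big(3\kappa\tilde\eta+6\nu\tilde\eta^2+o(1)\big),\qquad V_2=\lambda_0-\sum\frac{\rho_\pm d_\pm}{\h_\pm^2}=O(\eps)
\]
in $\Y^k$. Also $\Lambda(v)=\int(g_1\zeta+g_2p)$, with $g_1=\eps^j(2\lambda_0\tilde\eta+o(1))$ and $g_2=M\eta=\eps^j(\lambda_0\tilde\eta+o(1))$. For $\phi$ in a bounded set of Schwartz functions, \eqref{expand} yields
\begin{equation}\label{tests}
\begin{aligned}
\jb{q[v],\phi}&=\lambda_0\jb{\zeta,\phi}+O(\tn v),\\
\jb{B[v]+\lambda_0p,\phi}&=\eps^2\jb{\zeta,L\phi}+\jb{p,V_2\phi}+o(\eps)\tn v .
\end{aligned}
\end{equation}

\emph{Step 2: \textup{(H2)}.} Suppose that $v\in\X_0$, $\tn v=1$, and $H(v)\le o(1)$ along a sequence. Put $Z_\eps:=\eps\zeta$. Since $\m\le\lambda_0+\beta_0k^2$,
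\[
H(v)\ge\int\Big((\beta-\beta_0)|Z_\eps'|^2+(1+\eps^{-2}V_1)|Z_\eps|^2\Big)+C^{-1}\|p\|_\eps^2-O(\eps).
\]
So a weak limit $Z$ of $Z_\eps$ is nonzero and satisfies $\jb{LZ,Z}\le0$. It is also orthogonal to $\tilde\eta$ and $\tilde\eta'$, contradicting Lemma~\ref{gardner}. By \eqref{tests}, $Q$ has a negative direction. As $H$ is positive on a subspace of codimension two, $\ker Q$ must be simple.

\emph{Step 3: \textup{(H3)}.} Suppose that there are eigenfunctions with $\omega\in\R\setminus\{0\}$ along a sequence $\eps\to0$. Since $\jb{\su'+\lambda_0\eta',\eta'}\ne0$, we may add a multiple of $v_0$ to obtain a nonzero solution of \eqref{evp} with $\Lambda(v)=0$ and $\jb{q[v]+\lambda_0\zeta,\eta'}=0$. Combining the two equations gives
\begin{equation}\label{combined}
i\omega\big(q[v^\circ]+\lambda_0\zeta+\mu g_2\big)+\big(B[v^\circ]+\lambda_0p^\circ-\mu g_1\big)'=0 .
\end{equation}
Pairing with $\eta'$ removes the first term, and \eqref{tests} shows that $\eps^j|\mu|\lesssim\eps\tn{v^\circ}$. In particular $v^\circ\ne0$, and we normalize $\tn{v^\circ}=1$.

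Let $\alpha_1:=k\partial_k\m/\m$, with all symbols evaluated at $\eps k$. Then $0\le\alpha_1\lesssim\min\{1,\eps^2k^2\}$. A direct computation shows that $\cL^0_m(v)-\re\cL^0(v,\alpha_1v)$ has the symbol
\[
\m|\widehat p|^2+\m\big(c_p^2-1+k\partial_k(c_p^2)\big)|\widehat\zeta|^2 .
\]
By \eqref{H1}, and since $\m(c_p^2-1)\ge\eps^2(1+(\beta-\beta_0)k^2)$, this form is at least $C^{-1}\tn v^2$. Apply Lemma~\ref{dilation} with $v^\sharp=\alpha_1v^\circ$. By \eqref{expand} and the bound on $\mu$, all remaining terms are $O(\eps+\|\jb x^{-1}Z_\eps\|)$. Hence $Z_\eps=\eps\zeta$ has a nonzero weak limit $Z$ in $H^1$, and $Z\perp\tilde\eta,\tilde\eta'$.

Testing \eqref{combined} against a function not orthogonal to $Z$ and using \eqref{tests}, we get $\omega=O(\eps^2)$. Then $(p^\circ)'=-i\omega\zeta\to0$, so $p^\circ\rightharpoonup0$ in $L^2$. Dividing \eqref{combined} by $\eps$, we obtain in the limit
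\[
(LZ-\tilde\mu\tilde\eta)'=i\Omega Z,\qquad\Omega\in\R,\quad\tilde\mu\in\mathbb C .
\]
If $\Omega=0$, then $\jb{LZ,Z}=0$. If $\Omega\ne0$, then Lemma~\ref{gardner} shows that $Z$ is a multiple of $\tilde\eta'$. In both cases $Z=0$, a contradiction.
\end{proof}

\subsection{Continuation in the wave speed}

We return to the original variables.

\begin{proposition}\label{continuation}
Let $I\ni c\mapsto\eta_c\in H^4$ be a continuous curve of solitary waves satisfying \textup{(H1)} and \textup{(H2)}. The set $\mathcal S$ of speeds at which \textup{(H3)} fails either is all of $I$ or has no accumulation point in $I$.
\end{proposition}

\begin{proof}
By Lemma~\ref{family} we may assume, locally, that the curve is analytic. It suffices to show that every accumulation point $c_*$ of $\mathcal S$ is an interior point of $\mathcal S$, for then the set of accumulation points is open and closed. Let $c_n\to c_*$ in $\mathcal S\setminus\{c_*\}$, with eigenvalues $i\omega_n$.

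For $\omega\ne0$, the eigenfunctions are $v=(\chi',-i\omega\chi)$, where $\chi\in H^2$ solves
\[
\mathcal T(c,\omega)\chi:=i\omega q[v]+B[v]'=0 .
\]
The operator $\mathcal T$ is elliptic of order four, so eigenfunctions lie in every $H^k$.

\emph{Step 1: $\omega_n$ stays away from $0$ and $\infty$.} Add a multiple of $v_0$ to each eigenfunction to get a solution $v\in\X_0$ of \eqref{evp}. Then $|\mu|\lesssim\|\jb x^{-1}p\|$. Apply Proposition~\ref{virial} to the states with $(\zeta,p)=s\re(e^{i\omega t}v)$, and let $s\to0$; the condition $|\zeta'|\le2$ holds for small $s$. This gives \eqref{Ihigh} and \eqref{Ifar} for the quadratic part of $\I_A$ along the linearized flow. By \eqref{Ibounds}, the forcing $\mu v_0$ contributes $O((\W_1\E_1)^{1/2})$.

Average over a period in $t$, and use \eqref{Ihigh} with $A=1$ and then \eqref{Ifar} with $A\to\infty$. The result is
\[
\|v\|_\X\lesssim\|\jb x^{-1}v\|_{L^2},
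\]
uniformly in $n$. After normalization, there is thus a nonzero weak limit $v\in\X_0$. If $\omega_n\to0$, this contradicts Lemma~\ref{rigid}. If $|\omega_n|\to\infty$, dividing \eqref{evp} by $\omega_n$ gives $\zeta=q[v]=0$, again a contradiction. So along a subsequence $\omega_n\to\omega_*\in\R\setminus\{0\}$.

\emph{Step 2: exponential decay.} The flat operator $\mathcal T^0$ has symbol $\m\cdot((ck-\omega)^2-k^2c_p^2)$. By (H1), for real $\omega\ne0$ it has exactly two real zeros, both simple. Choose $a_0$ so small that, for $(c,\omega)$ near $(c_*,\omega_*)$, the symbol has only these two zeros in $|\operatorname{Im}k|\le a_0$, and $\mathcal T-\mathcal T^0$ is bounded from $H^2$ to $\Y^{-2}$.

If $\mathcal T\chi=0$ with real $(c,\omega)$, then $\mathcal T^0\chi\in\Y^{-2}$. The Fourier transform of $\mathcal T^0\chi$ is holomorphic in the strip, and it vanishes at the two zeros because $\widehat\chi\in L^2$. Therefore $\chi\in\Y^2$.

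For any $\chi\in\Y^2$, inverting the symbol on the lines $\operatorname{Im}k=\pm a_0$ and then using G\aa rding's inequality gives
\[
\|\chi\|_{\Y^2}\lesssim\|\mathcal T\chi\|_{\Y^{-2}}+\|\chi\|_{H^2}\lesssim\|\mathcal T\chi\|_{\Y^{-2}}+\|\chi\|_{L^2}.
\]
As $\Y^2\subset L^2$ is compact, $\mathcal T:\Y^2\to\Y^{-2}$ has finite-dimensional kernel and closed range.

\emph{Step 3: analyticity.} This operator is holomorphic in $(c,\omega)$ near $(c_*,\omega_*)$ in $\mathbb C^2$. By Lyapunov--Schmidt reduction, the set $\mathcal V$ on which it has a kernel is the common zero set of a family of holomorphic minors. It is therefore an analytic set, and it contains the points $(c_n,\omega_n)$. So it contains a complex curve through $(c_*,\omega_*)$.

By Lemma~\ref{rigid}, every point of $\mathcal V$ with real $c$ has real $\omega$. In particular $c$ is not constant on the curve, and by the open mapping theorem it takes all values near $c_*$. The real ones belong to $\mathcal S$.
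\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{A compactness lemma}

Assume (H1)--(H3) at $c_*$. For real $\phi=(\phi_1,\phi_2)\in C_c^\infty$, define functionals on $\X$ at $c=c_*$ by
\[
\ell_\phi(v):=\int\big(\phi_1\zeta+\phi_2q[v]\big),\qquad\ell^\dagger_\phi(v):=\int\big(\phi_1'p+\phi_2'B[v]\big),
\]
and let $\mathcal D:=\{\phi:\ell_\phi(v_0)=0\}$.

\begin{lemma}\label{ehrling}
For each $\epsilon>0$ there are a finite set $\mathcal D_\epsilon\subset\mathcal D$ and a constant $C_\epsilon$ such that, for all $v\in\X$ and $\omega\in\R$,
\[
\|\jb x^{-1}v\|_{L^2}^2\le\epsilon\|v\|_\X^2+C_\epsilon\Big(|\Lambda(v)|^2+|\jb{\zeta,\eta_{c_*}'}|^2+\sum_{\phi\in\mathcal D_\epsilon}\frac{|i\omega\ell_\phi(v)-\ell_\phi^\dagger(v)|^2}{1+\omega^2}\Big).
\]
\end{lemma}

\begin{proof}
Take a sequence that is dense in $\mathcal D$ for the $H^2$ norm. Suppose that, for every $n$, the inequality fails at some $(v_n,\omega_n)$ with $\|v_n\|_\X=1$ when we use the first $n$ terms and $C_\epsilon=n$. Along a subsequence, $v_n\rightharpoonup v\in\X_0$ and $\omega_n\to\omega\in[-\infty,\infty]$. By compactness, $\|\jb x^{-1}v\|^2\ge\epsilon$.

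If $\omega$ is finite, then $i\omega\ell_\phi(v)=\ell^\dagger_\phi(v)$ on $\mathcal D$. This is \eqref{evp} for some $\mu$, so $v=0$ by Lemma~\ref{rigid}. If $\omega$ is infinite, then $\ell_\phi(v)=0$ on $\mathcal D$, so $v$ is a multiple of $v_0$ and again vanishes.
\end{proof}

\subsection{The general criterion}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The number $r$ will be fixed in Step 3, and we take $\delta_0\ll r^3$. In the conditional case, \eqref{small} and interpolation with the $H^2$ bound give $\|\zeta'\|_{L^\infty}\le2$ for small $r$. So Proposition~\ref{virial} is available in both cases.

\emph{Step 1: modulation.} Regard the two conditions \eqref{orth} as equations for $(\xi,c)$. By \eqref{relP}, their residuals are $O(\E^{1/2})$. By \eqref{params} and Lemma~\ref{reg}, the derivatives of $\int\zeta q$ in $\xi$ and $c$ are $O(\E_1^{1/2})$. Thus the Jacobian is within $O(\E^{1/2})$ of a triangular matrix with diagonal entries $\|\eta_c'\|^2$ and $-\frac d{dc}P(U_c)\ne0$.

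The implicit function theorem gives $C^1$ functions $\xi(t),c(t)$ satisfying \eqref{orth} for as long as \eqref{small} holds. Moreover $|c_0-c_*|+\E(0)^{1/2}\lesssim\delta$, where $c_0:=c(0)$.

By \eqref{orth} and Lemma~\ref{reg}(c), $P(u)-P(U_c)=O(\E)$. Since $P$ is conserved, $|c-c_0|\lesssim\E(t)+\E(0)$. Conservation of $E$ and $P$ also gives
\[
\mathcal H_c(u(t))=\mathcal H_{c_0}(u(0))+\mathcal H_c(U_{c_0})-(c-c_0)\big(P(u(0))-P(U_{c_0})\big).
\]
By Lemma~\ref{energy}, $\E(t)\lesssim\E(0)+(\E(t)+\E(0))^2$. A continuity argument now proves \eqref{orbital}, and hence \eqref{small}, on all of $[0,T)$.

Put $\mu:=\dot\xi-c$. The time derivative of a functional is its derivative along \eqref{rel}, plus $\mu\partial_\xi+\dot c\,\partial_c$ applied to it. Differentiating the two conditions \eqref{orth} and using the last statement of Proposition~\ref{virial}, we get $|\mu|\lesssim\W_1^{1/2}+|\dot c|$ and $|\dot c|\lesssim\E_1+\E_1^{1/2}(|\mu|+|\dot c|)$. Therefore
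\begin{equation}\label{rates}
|\mu|\lesssim\W_1^{1/2}+\E_1,\qquad|\dot c|\lesssim\E_1 .
\end{equation}

\emph{Step 2: the virial estimate.} By \eqref{Ibounds} and \eqref{rates}, modulation changes $\dot\I_A$ by $O((\W_1\E_1)^{1/2}+r^3\E_A)$. Fix $T'<T$. Integrating \eqref{Ihigh} with $A=1$, and \eqref{Ifar} with $A\ge A_0$, we obtain
\begin{equation}\label{integrated}
\int_0^{T'}\E_A\,dt\le CA\delta^2+C\int_0^{T'}\W_1\,dt\qquad\text{for all }A\ge A_0,
\end{equation}
where $C$ is independent of $A$, $r$, and $T'$.

\emph{Step 3: the localized term.} Let $V(t):=w_A^{1/2}\hat v(t)$ for $t\in[0,T']$, and $V:=0$ otherwise. Then $\|V\|_\X^2\lesssim\E_A$. Since $w_1\le(w_1+A^{-2})w_A$, Lemma~\ref{reg} gives
\begin{equation}\label{W1}
\W_1\lesssim\|\jb x^{-1}V\|_{L^2}^2+(A^{-2}+r)\E_A .
\end{equation}
Fix $\epsilon>0$. For $\phi\in\mathcal D_\epsilon$, let $I_\phi(t):=\int(\phi_1\zeta+\phi_2q)$. By \eqref{rel},
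\[
\frac{dI_\phi}{dt}=\int(\phi_1'p+\phi_2'B)+\mu\,\partial_\xi I_\phi+\dot c\,\partial_cI_\phi .
\]
By \eqref{params}, $\partial_\xi I_\phi=\ell_\phi(v_0)+O(r^3)=O(r^3)$.

The functionals in Lemma~\ref{ehrling} are given by integration against Schwartz functions. On each of them, $V$ and $\hat v$ therefore differ by $o(1)\E_A^{1/2}$ as $A\to\infty$. By Lemma~\ref{reg}(b), \eqref{orthhat}, and \eqref{rates}, the four quantities
\[
I_\phi-\ell_\phi(V),\qquad\frac{dI_\phi}{dt}-\ell^\dagger_\phi(V),\qquad\Lambda(V),\qquad\jb{V_1,\eta_{c_*}'}
\]
are bounded on $[0,T']$ by $\varsigma\,\E_A^{1/2}$. Here $\varsigma\to0$ as $A\to\infty$ and $r\to0$, for fixed $\epsilon$.

Extending $I_\phi$ by zero adds to its derivative two point masses of size $O(\delta)$. These belong to $H^{-1}(\R_t)$, so
\[
\big\|\partial_t\ell_\phi(V)-\ell_\phi^\dagger(V)\big\|_{H^{-1}(\R_t)}^2\le C_\epsilon\delta^2+C\varsigma^2\int_0^{T'}\E_A\,dt .
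\]
Apply Lemma~\ref{ehrling} to the Fourier transform of $V$ in time, and integrate in $\omega$. By Plancherel's theorem and \eqref{W1},
\[
\int_0^{T'}\W_1\,dt\le C_\epsilon\delta^2+\big(C\epsilon+C_\epsilon\varsigma^2+CA^{-2}+Cr\big)\int_0^{T'}\E_A\,dt .
\]
Choose first $\epsilon$ small, then $A$ large and $r$ small. Combining with \eqref{integrated} yields $\int_0^{T'}\W_1\,dt\lesssim\delta^2$, uniformly in $T'$. Now \eqref{integrated} gives $\int_0^T\E_A\,dt\lesssim A\delta^2$ for every $A\ge1$. Together with \eqref{rates}, this proves \eqref{decay}.

\emph{Step 4: convergence.} Let $T=\infty$. By \eqref{decay}, $c(t)$ has a limit $c_+$ and $\xi(t)/t\to c_+$. For any $\phi\in C_c^\infty$, the function $I_\phi$ lies in $L^2(0,\infty)$ and has bounded derivative, so it tends to zero. Thus $\zeta\to0$ and $q\to0$ in distributions. As $\zeta$ is bounded in $L^\infty\cap BV_{\rm loc}$, it tends to zero in $L^p_{\rm loc}$ for every $p<\infty$. Finally, $\gamma=q+[\psi(x,\eta)]'$ converges in distributions to its value at $U_{c_+}$.
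\end{proof}

\subsection{Large-amplitude waves and stable branches}

\begin{proof}[Proof of Theorem~\ref{large}]
The waves of Proposition~\ref{largeprop} have slope $O(\beta^{-1/2})$, so Theorem~\ref{criterion} applies without an a priori bound.

For one fluid, $\sM=1/(1+y)$. Write $\lambda=\cosh^2U$ and $s=1/\cosh U$. The substitution $1+y=s^2\cosh^2t$ gives $\Pi=2\int_0^U(s-s^3\cosh^2t)\,dt$. Hence
\[
\frac{d\Pi}{ds}=s^2f(U),\qquad f(U):=(\cosh2U-2)U-\tfrac32\sinh2U .
\]
We have $f(0)=0$ and $df/dU=4\cosh U\,(U\sinh U-\cosh U)$. So $f$ first decreases and then increases, and it is negative precisely on an interval $(0,U_*)$. At $\lambda=8$,
\[
f=13\log(\sqrt8+\sqrt7)-3\sqrt{56}<13\cdot1.71-22.4<0 .
\]
Thus $d\Pi/d\lambda>0$ for $1<\lambda\le8$, that is, for $0<|y_\lambda|\le7/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{branch}]
Part (a) follows from Proposition~\ref{smallprop} and Theorem~\ref{criterion}, since the slope of these waves tends to zero. In part (b), (H1) holds along the curve by \eqref{H1}, and (H3) holds at one of its points by Proposition~\ref{largeprop} or \ref{smallprop}. Proposition~\ref{continuation} then shows that the speeds at which (H3) fails have no accumulation point in $I$.
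\end{proof}

\end{document}
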